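\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Fx}{\mathcal F_x}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The KP-I equation in the critical space]{Global well-posedness of the KP-I equation in the critical space $\dot H^{-1/2,0}(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

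\begin{abstract}
We prove that the KP-I initial-value problem is globally well-posed in the scaling-critical space $\dot H^{-1/2,0}(\R^2)$, for real data of any size, with a locally Lipschitz flow. Near the origin the flow is analytically conjugate to the linear flow, and solutions scatter. The main tool is an endpoint bilinear estimate which removes a logarithmic divergence from the Born series of the Lax operator. With it we construct symmetries that take any critical datum to a datum with compact Fourier support.
\end{abstract}

\maketitle

\section{Introduction}

The question studied here is whether the Kadomtsev--Petviashvili I equation is globally well-posed at the regularity singled out by scaling. The KP-I equation
\begin{equation}\label{kp}
\begin{cases}
u_t+u_{xxx}-3(u^2)_x-3\partial_x^{-1}u_{yy}=0,\qquad u(x,y,t):\R^2\times\R\to\R,\\
u(x,y,0)=\phi(x,y),
\end{cases}
\end{equation}
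is the extension of the Korteweg--de Vries (KdV) equation to waves with weak transverse dependence and strong surface tension. It is invariant under $u\mapsto\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)$, and this scaling preserves the norm of
\[
\cH=\dot H^{-1/2,0}(\R^2)=\{\phi\text{ real}:\ |\xi|^{-1/2}\widehat\phi(\xi,\eta)\in L^2(\R^2)\}.
\]

For KdV the endpoint questions have been answered. Guo \cite{Guo09} and Kishimoto \cite{Kish} proved global well-posedness in $H^{-3/4}(\R)$, with locally Lipschitz dependence, by overcoming a logarithmic divergence in the bilinear estimate. Below this index uniform continuity is lost \cite{CCT}. Killip and Vi\c san \cite{KV} reached $H^{-1}(\R)$, which is optimal \cite{Mol}. For KP-II, where the last term in \eqref{kp} has the other sign, Hadac, Herr and Koch \cite{HHK} proved global well-posedness and scattering for small data in $\cH$; see \cite{Chen} for recent work on scattering for that equation.

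The theory of KP-I has stayed far from the scaling exponent, because this equation has three-wave resonances. Molinet, Saut and Tzvetkov \cite{MST1} showed that its flow is not $C^2$ at the origin in any inhomogeneous space $H^{s_1,s_2}$. Koch and Tzvetkov \cite{KT} showed that the flow is not uniformly continuous on bounded sets of the energy space. Global well-posedness was proved in the second energy space in \cite{MST2,Kenig}, and in the energy space by Ionescu, Kenig and Tataru \cite{IKT}. Local well-posedness in $H^{s,0}$ was obtained for $s\ge1$ by Guo, Peng and Wang \cite{GPW}, and for $s>1/2$ by Guo \cite{Guo24} and by Kinoshita, Sanwal and Schippa \cite{KSS}; see also \cite{GM}. The exponent $1/2$ is one full derivative above scaling. With spatial weights, small data can be treated by iteration \cite{CIKS}, and their long-time behavior was studied in \cite{HN,HIT}.

A second approach is inverse scattering, based on the Lax pair of \cite{Dry} and developed in \cite{Man,FA,Zhou}. In its usual form it requires decay, regularity, and smallness or spectral hypotheses. We use the Lax pair, but we do not solve the inverse problem for large data. Let $\cH^\infty$ be the space of $\phi$ with $\partial^\alpha\phi\in\cH$ for all $\alpha$, and let $\|\cdot\|$ be the norm of $\cH$. Our main results are as follows.

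\begin{theorem}\label{main}
The problem \eqref{kp} is globally well-posed in $\cH$. More precisely:

(a) Existence. For $\phi\in\cH^\infty$ there is a unique solution $u\in C(\R;\cH^\infty)$.

(b) Unique extension. The map $\phi\mapsto u$ has a unique continuous extension $\Phi:\cH\to C(\R;\cH)$. The maps $\Phi_t\phi=(\Phi\phi)(t)$ form a group.

(c) Lipschitz continuity. Every $\phi_0\in\cH$ has a neighborhood $\cO$ such that, for every $T>0$,
\[
\sup_{|t|\le T}\|\Phi_t\phi-\Phi_t\phi'\|\le C(\phi_0,T)\|\phi-\phi'\|,\qquad \phi,\phi'\in\cO .
\]

(d) Persistence of regularity. If $\phi\in\cH\cap\dot H^{s,0}$ with $|s|<1/2$, then $\Phi\phi\in C(\R;\dot H^{s,0})$. If $\phi\in\cH\cap L^2$, then $u=\Phi\phi$ satisfies $(u_t+u_{xxx}-3(u^2)_x)_x=3u_{yy}$ in the sense of distributions.
\end{theorem}

For small data we describe the flow for all times. Let $W(t)$ be the linear KP-I group.

\begin{theorem}\label{small}
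There are $\varepsilon>0$ and a real analytic diffeomorphism $\Psi$ from the ball $\{\|\phi\|<4\varepsilon\}$ onto a neighborhood of $0$ in $\cH$ such that, for $\|\phi\|<\varepsilon$ and $t\in\R$,
\[
\|\Phi_t\phi\|\le2\|\phi\|,\qquad \Phi_t\phi=\Psi^{-1}W(t)\Psi(\phi).
\]
Moreover, there are $\phi_\pm\in\cH$ with $\|\Phi_t\phi-W(t)\phi_\pm\|\to0$ as $t\to\pm\infty$.
\end{theorem}

Thus the loss of smoothness of the flow found in \cite{MST1,KT} does not occur near the origin of the critical space. Scattering does need a hypothesis on the data, since the lump $-2\partial_x^2\log((x-3t)^2+y^2+1)$ is a traveling wave in $\cH^\infty$.

We now outline the proof. Regard $y$ as the time in the Schr\"odinger equation
\begin{equation}\label{schr}
i\psi_y+\psi_{xx}=u\psi,
\end{equation}
and put $\wt u(y)=e^{-iy\partial_x^2}u(\cdot,y)e^{iy\partial_x^2}$. The Hilbert--Schmidt norm of the first Born term $\int\wt u\,dy$ is exactly $\|u\|$; this is the dual form of a bilinear identity of Ozawa and Tsutsumi \cite{OT}. The key estimate concerns the second term:
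\begin{equation}\label{key}
\Big\|\iint_{y_1>y_2}\wt u_1(y_1)\wt u_2(y_2)\,dy_1dy_2\Big\|_{\mathrm{HS}}\lesssim\|u_1\|\,\|u_2\| .
\end{equation}
The Christ--Kiselev decomposition \cite{CK} of $\{y_1>y_2\}$ misses \eqref{key} by a logarithm. We remove this loss by observing that, in the dual trilinear form, one of the three values of $y$ is a convex combination of the other two. The higher Born terms are then bounded as in the extension theorem of Lyons \cite{Lyons}. Hence the scattering operator of \eqref{schr} is an entire function of $u$ with values in $1+\mathrm{HS}$. For Lebesgue potentials and larger Schatten classes, bounds of this type go back to \cite{FLLS}.

The scattering operator does not determine a large solution, since it does not detect lumps. We therefore use the squared eigenfunction symmetries $\partial_su=2\partial_x|\psi|^2$, which are classical for the KP hierarchy \cite{Oevel}. We show that their Hilbert--Schmidt superpositions generate complete flows on $\cH$, and that these flows can remove all the high frequencies of any given datum. The resulting datum is covered by \cite{IKT}. Undoing the symmetry at time $t$ gives the solution. The idea of a nonlinear Fourier transform at critical regularity was carried out for the Davey--Stewartson II equation, by different means, in \cite{NRT}.

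\begin{remark}
The space $\cH$ imposes a condition at $\xi=0$ and does not contain $L^2$. We make no claim about the inhomogeneous space $H^{-1/2,0}$. For general $\phi\in\cH$ the solution is understood as in Theorem \ref{main} (b), that is, as the limit of smooth solutions.
\end{remark}

Section 2 fixes the notation. Section 3 contains the estimates for \eqref{schr}, and Section 4 constructs the symmetries. Theorems \ref{main} and \ref{small} are proved in Section 5.

\section{Notation and Definitions}

We write $\widehat u(\xi,\eta)=\int e^{-i(x\xi+y\eta)}u\,dxdy$, and $\Fx u(\xi,y)$ for the transform in $x$ alone. The spaces $H^{s,0}$ and $\dot H^{s,0}$ have the Fourier weights $\langle\xi\rangle^s$ and $|\xi|^s$, and $H^\infty=\bigcap_kH^k$. A map between Banach spaces is \emph{smooth} if it is $C^\infty$ over $\R$.

Let $\cH_\C$ be the complexification of $\cH$, with the norm
\[
\|u\|^2=\frac1{(2\pi)^2}\int\frac{|\widehat u|^2}{2|\xi|}\,d\xi d\eta=\int\bar u\,(2|\partial_x|)^{-1}u\,dxdy .
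\]
Since $\|u\|_{L^2}^2\lesssim\|u\|\|u_x\|$ and $\|f_x\|\lesssim\|f\|_{H^{1,0}}$, we have $\cH^\infty\subset H^\infty(\R^2)$, and $f_x\in\cH^\infty$ for real $f\in H^\infty(\R^2)$. Put
\[
L=-\partial_x^3+3\partial_x^{-1}\partial_y^2,\qquad W(t)=e^{tL},\qquad \cK(u)=Lu+3(u^2)_x .
\]
The symbol of $L$ is $i\omega$, where $\omega=\xi^3+3\eta^2/\xi$. A \emph{smooth solution} is a function $u\in C(\R;\cH^\infty)$ such that
\begin{equation}\label{duhamel}
u(t)=W(t)u(0)+3\int_0^tW(t-s)(u^2)_x(s)\,ds .
\end{equation}

For an interval $I$, $1_I$ denotes multiplication by the indicator of $\{y\in I\}$. It is an orthogonal projection on $\cH_\C$, and $I\mapsto\|1_Iu\|^2$ is a finite measure without atoms. Let $P_K$ be the Fourier projection onto $\{|\xi|+|\eta/\xi|\le2K\}$, and let $Q_K=1-P_K$. Let $\cJ$ be the multiplier $i\operatorname{sgn}\xi$, which is unitary on $\cH$.

Let $\cN$ be the dense set of $u\in\cH_\C$ for which $\Fx u$ has compact support in $\{\xi\ne0\}\times\R$. It is preserved by $1_I$. We write
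\[
\nu_u(I)=\int_I\|u(\cdot,y)\|_{L^\infty}\,dy,
\]
which is finite for $u\in\cN$.

On $L^2(\R)$ we use the operators
\[
p=-i\partial_x,\qquad U(y)=e^{-iyp^2},\qquad A=-4\partial_x^3=4ip^3 .
\]
We denote the Hilbert--Schmidt class by $(\fS_2,\|\cdot\|_2)$ and its self-adjoint part by $\fS$. Recall that $\|F\|_{\op}\le\|F\|_2$. For $u\in\cN$ set
\[
\wt u(y)=U(-y)u(\cdot,y)U(y),\qquad \cT u=\int\wt u(y)\,dy .
\]
In the Fourier variable, $\cT u$ has the kernel $(2\pi)^{-1}\widehat u(l-l',l'^2-l^2)$. The change of variables $(\xi,\eta)=(l-l',l'^2-l^2)$ has Jacobian $2|\xi|$. Therefore $\cT$ extends to a unitary map $\cH_\C\to\fS_2$, and $\cT\cH=\fS$.

For $a\in\R^2$ let $\tau_au=u(\cdot+a)$ and $R_a=e^{ia_1p-ia_2p^2}$. Since $\omega=4(l^3-l'^3)$ and $|\xi|+|\eta/\xi|=2\max(|l|,|l'|)$, we have
\begin{equation}\label{intertwine}
\begin{gathered}
\cT W(t)u=e^{tA}(\cT u)e^{-tA},\qquad \cT\tau_au=R_a(\cT u)R_a^*,\\
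\cT P_Ku=1_{|p|\le K}(\cT u)1_{|p|\le K}.
\end{gathered}
\end{equation}

Translations act on $\cH$ by $\tau_a$, on $L^2(\R)$ by $R_a$, and on $\fS$ by conjugation with $R_a$. The smooth vectors of these actions are $\cH^\infty$, $H^\infty(\R)$ and $\fS^\infty=\cT\cH^\infty$. We will use the following principle.

\smallskip\noindent
(E) \emph{A smooth map between open subsets of products of these spaces which commutes with small translations maps smooth vectors to smooth vectors, continuously.}
\smallskip

\noindent Indeed, by the chain rule the derivatives of $a\mapsto F(\tau_aw)$ at $a=0$ are continuous functions of the derivatives of $a\mapsto\tau_aw$.

Finally we recall the Weyl calculus \cite[Chapter 1]{Fol}. For $\zeta=(\xi,b)$ let $\pi(\zeta)=e^{i(\xi x+bp)}$ and $\Op(f)=\int f(\zeta)\pi(\zeta)\,d\zeta$. We call $f$ the \emph{symbol} of $\Op(f)$. With $\zeta_1\wedge\zeta_2=\xi_1b_2-\xi_2b_1$,
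\begin{equation}\label{weyl}
\begin{gathered}
\pi(\zeta_1)\pi(\zeta_2)=e^{-i\zeta_1\wedge\zeta_2/2}\pi(\zeta_1+\zeta_2),\\
\tr(\Op(f)\Op(g))=2\pi\int f(\zeta)g(-\zeta)\,d\zeta .
\end{gathered}
\end{equation}
Since $U(-y)e^{i\xi x}U(y)=\pi(\xi,2y\xi)$, the symbol $f$ of $\cT u$ is given by
\[
f(\xi,2y\xi)=\frac{\Fx u(\xi,y)}{4\pi|\xi|}.
\]
Thus $1_I$ acts on symbols as the restriction to the double sector $\{b/(2\xi)\in I\}$.

\section{Bilinear and Multilinear Estimates}

We start with \eqref{key}.

\begin{proposition}[Bilinear estimate]\label{bilinear}
For $u_1,u_2\in\cN$, the operator
\[
M(u_1,u_2)=\iint_{y_1>y_2}\wt u_1(y_1)\wt u_2(y_2)\,dy_1dy_2
\]
satisfies $\|M(u_1,u_2)\|_2\lesssim\|u_1\|\|u_2\|$.
\end{proposition}

\begin{proof}
Let $u_1,u_2,u_3\in\cN$ have norm at most $1$, and let $f_j\in L^1\cap L^2$ be the symbol of $\cT u_j$. For bounded $m$ put
\[
\Lambda(m)=2\pi\int_{\zeta_1+\zeta_2+\zeta_3=0}m\,e^{-i\zeta_1\wedge\zeta_2/2}f_1(\zeta_1)f_2(\zeta_2)f_3(\zeta_3)\,d\zeta_1d\zeta_2 ,
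\]
and write $y_j=b_j/(2\xi_j)$. The integral converges absolutely. By \eqref{weyl}, the symbol of $M(u_1,u_2)$ is dominated by $|f_1|*|f_2|\in L^2$, and
\[
\tr\big(M(u_1,u_2)\cT u_3\big)=\Lambda(1_{y_1>y_2}).
\]
It suffices to bound this quantity. For intervals $I_1,I_2,I_3$, \eqref{weyl} also gives
\begin{equation}\label{tensor}
\Big|\Lambda\Big(\prod_j1_{I_j}(y_j)\Big)\Big|=\Big|\tr\prod_j\cT(1_{I_j}u_j)\Big|\le\prod_j\|1_{I_j}u_j\| .
\end{equation}

After splitting each $u_j$ into two parts, we may assume that each $\xi_j$ has a fixed sign. Since $\sum\xi_j=0$, exactly two of them, say $\xi_i$ and $\xi_j$, have the same sign. Let $n$ be the third index. From $\sum b_j=0$ we get
\begin{equation}\label{convex}
y_n=\frac{\xi_iy_i+\xi_jy_j}{\xi_i+\xi_j},
\end{equation}
so $y_n$ lies between $y_i$ and $y_j$. The order of $y_i,y_j$ therefore determines the order of all three numbers. Exchanging $i$ and $j$ if necessary, we have $1_{y_1>y_2}=1_{y_i>y_j}$ almost everywhere.

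Let $\mu(I)=\sum_{r=1}^3\|1_Iu_r\|^2$. By repeated bisection we obtain partitions $\mathcal P_k$ of $\R$ into $2^k$ intervals of equal $\mu$-measure, which is at most $3\cdot2^{-k}$. Let $I^-,I^+\in\mathcal P_{k+1}$ be the left and right halves of $I\in\mathcal P_k$. The pairs of points that are never separated form a $\mu\otimes\mu$-null set. Hence, almost everywhere on the set where $f_if_j\neq0$,
\[
1_{y_i>y_j}=\sum_{k\ge0}\sum_{I\in\mathcal P_k}1_{I^+}(y_i)1_{I^-}(y_j)
=\sum_{k\ge0}\sum_{I\in\mathcal P_k}1_{I^+}(y_i)1_{I^-}(y_j)1_I(y_n).
\]
The second equality follows from \eqref{convex}. Now \eqref{tensor} gives
\[
|\Lambda(1_{y_1>y_2})|\le\sum_{k\ge0}2^k(3\cdot2^{-k})^{3/2}\lesssim1 .\qedhere
\]
\end{proof}

Without the factor $1_I(y_n)$, every $k$ would contribute $O(1)$ to the last sum. This is the logarithmic divergence mentioned in the introduction.

In the next proposition we allow potentials with values in the complex $2\times2$ matrices, acting on $L^2(\R;\C^2)$. For such a potential with entries in $\cN$, the scattering operator is the Dyson series
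\[
S(u)=1+\sum_{n\ge1}(-i)^nM_n(u),\qquad M_n(u)=\int_{y_1>\dots>y_n}\wt u(y_1)\cdots\wt u(y_n)\,dy .
\]
It converges in operator norm, since $\nu_u(\R)<\infty$.

\begin{proposition}[Scattering operator]\label{scat}
The map $u\mapsto S(u)-1$ extends to an entire map from $\cH_\C^{2\times2}$ to the Hilbert--Schmidt class. This map and its derivatives are bounded on bounded sets.
\end{proposition}

\begin{proof}
Let $a_n$ be the best constant in $\|M_n(u)\|_2\le a_n\|u\|^n$. Then $a_1=1$, and $a_2<\infty$ by Proposition \ref{bilinear} applied to the entries. Let $n\ge3$ and assume that $a_1,\dots,a_{n-1}$ are finite. Normalize $\|u\|=1$, and define $\mathcal P_k$ as above from the measure $\|1_Iu\|^2$. We iterate the identity
\[
M_n(1_Iu)=M_n(1_{I^+}u)+M_n(1_{I^-}u)+\sum_{m=1}^{n-1}M_m(1_{I^+}u)M_{n-m}(1_{I^-}u).
\]
Estimating the $y_1$ integral in operator norm, we see that the remainder after $k$ steps satisfies
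\[
\sum_{I\in\mathcal P_k}\|M_n(1_Iu)\|_2\le\nu_u(\R)\,a_{n-1}2^{-k(n-1)/2}\to0 .
\]
Consequently
\[
a_n\le\sum_{k\ge0}2^k2^{-(k+1)n/2}\sum_{m=1}^{n-1}a_ma_{n-m}=\frac1{2^{n/2}-2}\sum_{m=1}^{n-1}a_ma_{n-m}.
\]
Comparison with the Catalan numbers gives $a_n\le C_0^n$. By polarization, each $M_n$ extends to a continuous polynomial. So $S$ is analytic for $\|u\|<1/C_0$, and $\|S(u)-1\|_2\le1$ for $\|u\|\le 1/(2C_0)$.

For general $u$, split $\R$ into consecutive intervals $I_1,\dots,I_n$ with $\|1_{I_j}u\|\le1/(4C_0)$ and $n\lesssim1+\|u\|^2$. For $v$ with entries in $\cN$ we have
\begin{equation}\label{product}
S(v)=S(1_{I_n}v)\cdots S(1_{I_1}v).
\end{equation}
On the ball $\|v-u\|<1/(4C_0)$ the right side is analytic, and its Hilbert--Schmidt distance from $1$ is at most $2^n$. These local extensions agree by density. Cauchy's inequalities bound the derivatives.
\end{proof}

From now on potentials are scalar unless stated otherwise. Put
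\[
\Omega(y;u)=S(1_{(-\infty,y)}u),\qquad \psi[u,\theta](\cdot,y)=U(y)\Omega(y;u)\theta\quad(\theta\in L^2(\R)).
\]
The operator $\Omega(y;u)$ is continuous in $y\in[-\infty,\infty]$, and it is unitary for real $u$. By density, \eqref{product} holds for all potentials and all partitions, and
\begin{equation}\label{cov}
S(\tau_au)=R_aS(u)R_a^*,\qquad \tau_a\psi[u,\theta]=\psi[\tau_au,R_a\theta].
\end{equation}
If $u\in\cH\cap H^{1,0}$, truncation of $\Fx u$ gives elements of $\cN$ that converge to $u$ in both $\cH$ and $L^2_yL^\infty_x$. Therefore
\begin{equation}\label{volterra}
\Omega(y_1;u)-\Omega(y_0;u)=-i\int_{y_0}^{y_1}\wt u(y)\Omega(y;u)\,dy\qquad(u\in\cH\cap H^{1,0}).
\end{equation}
For $u_1,u_2,u\in\cH$ and $v\in\cN$ we define
\[
D(u_1,u_2)v=\int\Omega(y;u_1)^*\,\wt v(y)\,\Omega(y;u_2)\,dy,\qquad D_u=D(u,u).
\]

\begin{proposition}[Products of solutions]\label{dens}
(a) $D(u_1,u_2)$ extends to a bounded operator $\cH_\C\to\fS_2$. It depends smoothly on $(u_1,u_2)$, with derivatives bounded on bounded sets.

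(b) $D_u$ maps $\cH$ into $\fS$, and $\|D_u\|\lesssim1+\|u\|$.

(c) The function $\partial_x\big(\overline{\psi[u_1,\theta_1]}\,\psi[u_2,\theta_2]\big)$ belongs to $\cH_\C$, and depends smoothly on $u_j\in\cH$ and $\theta_j\in L^2(\R)$.

(d) Let $u\in\cH^\infty$, $\theta\in H^\infty(\R)$ and $\psi=\psi[u,\theta]$. Then $\psi$ solves \eqref{schr}, and all its derivatives are bounded in $L^\infty_yL^2_x$. For all $\alpha,\beta$, the function $\partial_x(\partial^\alpha\bar\psi\,\partial^\beta\psi)$ belongs to $\cH_\C$ and depends continuously on $u\in\cH^\infty$.
\end{proposition}

\begin{proof}
For $u_1,u_2,v\in\cN$, the upper right entry of
\[
S\begin{pmatrix}u_1&v\\0&u_2\end{pmatrix}
\]
is $-iS(u_1)D(u_1,u_2)v$. So (a) follows from Proposition \ref{scat} and density.

For (b), split $\R$ into $n\lesssim1+\|u\|^2$ intervals $I_j$ with $\|1_{I_j}u\|\le1$. If $\Omega_j$ is the value of $\Omega(\cdot;u)$ at the left end of $I_j$, then
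\[
D_u(1_{I_j}v)=\Omega_j^*\,D_{1_{I_j}u}(1_{I_j}v)\,\Omega_j .
\]
Since $\Omega_j$ is unitary, $\|D_uv\|_2\lesssim\sum_j\|1_{I_j}v\|\le\sqrt n\,\|v\|$. Self-adjointness for real $v$ is clear from the definition.

Part (c) follows from (a) by duality, because for $v\in\cN$
\begin{equation}\label{dual}
\int v\,\overline{\psi[u_1,\theta_1]}\,\psi[u_2,\theta_2]\,dxdy=\big\langle (D(u_1,u_2)v)\theta_2,\theta_1\big\rangle_{L^2}.
\end{equation}

For (d), note that $(u,\theta)\mapsto\psi[u,\theta]$ is smooth with values in $C_b(\R;L^2)$. By \eqref{cov}, $a\mapsto\tau_a\psi$ is smooth in that space, and \eqref{volterra} gives \eqref{schr}. By (c) and \eqref{cov}, the map $(a,a')\mapsto\partial_x(\overline{\tau_a\psi}\,\tau_{a'}\psi)$ is smooth in $\cH_\C$. Differentiating at $a=a'=0$ gives the last claim.
\end{proof}

We regard $D_u$ as an operator $\cH\to\fS$ between real Hilbert spaces, with adjoint $D_u^*$. It need not be invertible, but it is almost isometric at high frequency.

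\begin{proposition}[High frequencies]\label{high}
For every $u\in\cH$,
\[
\lim_{K\to\infty}\|Q_K(D_u^*D_u-1)Q_K\|=0 .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{dens} (a) we may assume $u\in\cN$. Fix $\delta>0$. Split $\R$ into finitely many consecutive intervals $I_j$ of positive length with $\nu_u(I_j)\le\delta$. Let $\Omega_j$ be the value of $\Omega=\Omega(\cdot;u)$ at the left end of $I_j$. For $v\in\cH$ put $v_j=1_{I_j}v$ and $Z_j=\cT v_j$. By \eqref{volterra} and Fubini's theorem, first for $v\in\cN$,
\[
D_uv_j-\Omega_j^*Z_j\Omega_j=i\int_{I_j}\Omega(s)^*\big[\wt u(s),\cT(1_{(s,\infty)}v_j)\big]\Omega(s)\,ds .
\]
Hence
\begin{equation}\label{step}
\Big\|D_uv-\sum_j\Omega_j^*Z_j\Omega_j\Big\|_2\le2\sum_j\nu_u(I_j)\|v_j\|\le2(\delta\nu_u(\R))^{1/2}\|v\| .
\end{equation}
The $Z_j$ are orthogonal. With $C_{ij}=\Omega_j\Omega_i^*$ we therefore have
\[
\Big\|\sum_j\Omega_j^*Z_j\Omega_j\Big\|_2^2=\|v\|^2+\sum_{i\ne j}\langle C_{ij}Z_iC_{ij}^*-Z_i,Z_j\rangle .
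\]
If $|i-j|=1$, then $\|C_{ij}-1\|_{\op}\le\delta$. These terms contribute at most $4\delta\|v\|^2$.

We claim that each term with $|i-j|\ge2$ tends to zero as $K\to\infty$, uniformly for $v=Q_Kv$ with $\|v\|\le1$. Together with \eqref{step}, this proves the proposition, since $\delta$ is arbitrary. Write $C_{ij}=1+F$ with $F\in\fS_2$. Split $Z_i=Z^{hi}+Z^{lo}$ according to $|\xi|>R$ and $|\xi|\le R$.

Consider first $Z^{hi}$. Up to an arbitrarily small error, which is uniform in $R$ and $v$, we may replace $F$ by an operator whose symbol is supported in a ball $\{|\zeta|\le r\}$. By \eqref{weyl}, the symbol of $(1+F)Z^{hi}(1+F)^*-Z^{hi}$ is then supported within distance $2r$ of
\[
\{(\xi,2y\xi):\ |\xi|>R,\ y\in I_i\}.
\]
For large $R$ this neighborhood misses the sector of $I_j$. To see this, choose $y_*$ between $I_i$ and $I_j$, at distance at least $d>0$ from both. Suppose that $(\xi,2y\xi)$ and $(\xi',2y'\xi')$ are within distance $2r$, where $y\in I_i$, $y'\in I_j$ and $|\xi|>R>2r$. Then $(y-y_*)\xi$ and $(y'-y_*)\xi'$ have opposite signs, which forces $2dR\le2r(1+2|y_*|)$. We fix $R$ so large that this is false. The contribution of $Z^{hi}$ is then only the approximation error.

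For $Z^{lo}$, which is self-adjoint, we have
\[
\|C_{ij}Z^{lo}C_{ij}^*-Z^{lo}\|_2\le2\|FZ^{lo}\|_2\le2\|F1_{|p|>r'}\|_{\op}+2\|F\|_{\op}\|1_{|p|\le r'}Z^{lo}\|_2 .
\]
The first term is small for large $r'$. The kernel of $Z^{lo}$ is supported in $|l-l'|\le R$. So, with $m=r'+R$, \eqref{intertwine} gives
\[
\|1_{|p|\le r'}Z^{lo}\|_2\le\|P_m1_{I_i}Q_Kv\| .
\]
Fix $\xi$ with $0<|\xi|\le2m$, and let $K\ge4m$. The projection $P_m$ restricts to $|\eta|\le2m|\xi|$, and $Q_K$ restricts to $|\eta'|\ge(2K-2m)|\xi|$. Off the diagonal, the kernel of $1_{I_i}$ is $O(|\eta-\eta'|^{-1})$. Thus, for each such $\xi$, the operator $P_m1_{I_i}Q_K$ on $L^2_\eta$ has Hilbert--Schmidt norm $O(\sqrt{m/K})$, uniformly in $\xi$. This proves the claim.
\end{proof}

\section{Dressing Transformations}

For $G\in\fS$ we define a vector field on $\cH$ by
\[
Y_G(u)=\cJ D_u^*G .
\]
It is linear in $G$. If $G=\langle\cdot,\theta\rangle\theta$, then \eqref{dual} and the formula for the norm of $\cH$ give $D_u^*G=2|\partial_x|\,|\psi[u,\theta]|^2$. That is,
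\begin{equation}\label{square}
Y_G(u)=2\partial_x|\psi[u,\theta]|^2 .
\end{equation}

By Proposition \ref{dens}, $Y_G$ is smooth and Lipschitz on bounded sets, and
\[
\|Y_G(u)\|\lesssim\|G\|_2(1+\|u\|).
\]
So the equation $\partial_sw=Y_G(w)$ has global solutions. Let $\Gamma_G$ be its time-one map. Then $\Gamma_{sG}$ is the time-$s$ map, $\Gamma_{-G}=\Gamma_G^{-1}$, and
\[
1+\|\Gamma_G(u)\|\le e^{C\|G\|_2}(1+\|u\|).
\]
The map $(G,u)\mapsto\Gamma_G(u)$ is smooth, and Lipschitz on bounded sets. It commutes with translations by \eqref{cov}, and so does $(u,v)\mapsto D_uv$.

We first show that these transformations can remove the high frequencies.

\begin{proposition}[Reduction to bounded frequencies]\label{reduce}
For each $\phi_0\in\cH$ there are a ball $\cO$ centered at $\phi_0$, a number $K$, and a bounded Lipschitz map $G:\cO\to\fS$ such that
\[
\Gamma_{G(\phi)}(\phi)\in P_K\cH\qquad\text{for all }\phi\in\cO .
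\]
If $\phi\in\cO\cap\cH^\infty$, then $G(\phi)\in\fS^\infty$.
\end{proposition}

\begin{proof}
The map $F(g,\phi)=\Gamma_{D_\phi g}(\phi)$ is smooth on $\cH\times\cH$, and
\[
F(0,\phi)=\phi,\qquad \partial_gF(0,\phi)=\cJ D_\phi^*D_\phi .
\]
Choose $r>0$ such that $\|\partial_gF(g,\phi)-\partial_gF(0,\phi_0)\|\le1/4$ whenever $\|g\|\le r$ and $\|\phi-\phi_0\|\le r$. By Proposition \ref{high}, we may then choose $K$ such that
\[
\|Q_K(D_{\phi_0}^*D_{\phi_0}-1)Q_K\|\le1/4,\qquad \|Q_K\phi_0\|\le r/8 .
\]
Let $\cO=\{\|\phi-\phi_0\|<r/8\}$. For $\phi\in\cO$, the map
\[
g\mapsto g-\cJ^{-1}Q_KF(g,\phi)
\]
has Lipschitz constant at most $1/2$ on the ball of radius $r$ in $Q_K\cH$. Its value at $0$ has norm at most $r/4$. It therefore has a unique fixed point $g(\phi)$ in this ball, and $\|g(\phi)\|\le r/2$.

The function $g$ is Lipschitz, and it is smooth by the implicit function theorem. By uniqueness, $g(\tau_a\phi)=\tau_ag(\phi)$ whenever $\phi,\tau_a\phi\in\cO$. We take $G(\phi)=D_\phi g(\phi)$. The last assertion follows from (E).
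\end{proof}

To solve \eqref{kp} for data in $P_K\cH$ we use the following result. Let $E^\sigma$ be the space of real functions with
\[
\big(\langle\xi\rangle^\sigma+|\eta/\xi|\langle\xi\rangle^{\sigma-1}\big)\widehat u\in L^2,
\]
and let $E^\infty=\bigcap_{\sigma\ge1}E^\sigma$.

\begin{theorem}[{\cite[Theorem 1.1 (a)]{IKT}}]\label{ikt}
For $\phi\in E^\infty$, the problem \eqref{kp} has a unique solution $u\in C(\R;E^\infty)$. For all $T>0$ and $\sigma=1,2,\dots$,
\[
\sup_{|t|\le T}\|u(t)\|_{E^\sigma}\le C(T,\sigma,\|\phi\|_{E^\sigma}).
\]
\end{theorem}

The equation in \cite{IKT} differs from \eqref{kp} by constant rescalings of $u$ and $y$. Define
\[
\cD=\{w\in\cH^\infty:\ \partial_x^{-1}w_y\in H^\infty(\R^2),\ \partial_x^{-1}w_{yy}\in\cH\}.
\]
For $w\in\cD$ we have $\cK(w)\in\cH\cap H^\infty(\R^2)$.

\begin{lemma}[Smooth solutions]\label{smooth}
(a) Two smooth solutions $u,u'$ satisfy
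\[
\|u(t)-u'(t)\|\le\|u(0)-u'(0)\|\exp\Big(C\Big|\int_0^t\|(u+u')(s)\|_{L^\infty_yH^2_x}\,ds\Big|\Big).
\]

(b) For $z_0\in P_K\cH$ there is a smooth solution $z$ with $z(0)=z_0$. It satisfies $z\in C^1(\R;\cH)$, $z(t)\in\cD$ and $z_t=\cK(z)$. On bounded subsets of $P_K\cH$, the map $z_0\mapsto z\in C([-T,T];\cH)$ is bounded and Lipschitz.
\end{lemma}

\begin{proof}
(a) Put $v=u-u'$ and $a=u+u'$. By \eqref{duhamel} and the skew-adjointness of $\cJ$,
\[
\frac d{dt}\|v\|^2=3\int v\,\cJ(av)\,dxdy=\frac32\int v\,[\cJ,a]v\,dxdy .
\]
In the Fourier variable, the kernel of $[\cJ,a]$ is supported in $\xi\xi'<0$. There $|\xi\xi'|^{1/2}\le|\xi-\xi'|$. By Young's inequality the right side is at most
\[
C\|v\|^2\sup_y\|\xi\Fx a(\xi,y)\|_{L^1_\xi}\lesssim\|a\|_{L^\infty_yH^2_x}\|v\|^2 ,
\]
and Gronwall's inequality gives (a).

(b) We have $\|z_0\|_{E^\sigma}\le C(K,\sigma)\|z_0\|$. Let $z$ be the solution from Theorem \ref{ikt}. We claim that $\partial_y^mz\in L^\infty([-T,T];H^{k,0})$ for all $m$ and $k$. This holds for $m\le1$. Assume it up to some $m\ge1$.

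Let $z^h=z(x,y+h,t)$, let $\delta_h$ be the corresponding difference quotient, and put $v=\delta_h\partial_y^mz$. Then
\[
v_t=Lv+3\partial_x\big((z+z^h)v\big)+f_x .
\]
Here $f$ is a linear combination of products of $g_j=\delta_h\partial_y^jz$, $j<m$, with translates of $\partial_y^{m-j}z$. Uniformly in $h$,
\[
\|g_j\|_{L^\infty_yH^k_x}^2\lesssim\|g_j\|_{H^{2k,0}}\|\partial_yg_j\|_{L^2}\lesssim1+\|v\|_{L^2}.
\]
Hence $\|f\|_{H^{k,0}}\lesssim1+\|v\|_{L^2}$ for each $k$. All $x$-derivatives of $z$ are bounded. So the $H^{k,0}$ energy estimate bounds $v$ uniformly in $h$, and the claim follows for $m+1$.

By interpolation, $z\in C(\R;H^\infty)$. Then \eqref{duhamel} gives $z\in C(\R;\cH^\infty)$ and $\partial_x^{-1}z_y\in C(\R;H^\infty)$. In particular $z_t\in C(\R;H^\infty)$, so $(z^2)_x\in C^1(\R;\cH)$. Also $Lz_0\in\cH$, since $\omega$ is bounded on the support of $\widehat z_0$. An integration by parts in \eqref{duhamel} now gives $z\in C^1(\R;\cH)$ and $Lz\in C(\R;\cH)$. Thus $z(t)\in\cD$.

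The last assertion follows from (a), Theorem \ref{ikt} and the embedding $E^4\subset L^\infty_yH^2_x$. For boundedness, take $u'=0$ in (a).
\end{proof}

The next lemma is the only place where the Lax pair is used.

\begin{lemma}[Lax identities]\label{lax}
Let $w\in\cD$ and $\theta\in H^\infty(\R)$. Then
\begin{equation}\label{laxS}
\big(dS(w)\cK(w)\big)\theta=AS(w)\theta-S(w)A\theta .
\end{equation}
If $G$ is a real linear combination of operators $\langle\cdot,\theta\rangle\theta$ with $\theta\in H^\infty(\R)$, and $v=Y_G(w)$, then
\begin{equation}\label{laxY}
dY_G(w)\cK(w)+Y_{[A,G]}(w)=Lv+6(wv)_x .
\end{equation}
\end{lemma}

\begin{proof}
Put $k=\cK(w)$, $\psi=\psi[w,\theta]$, and
\[
B=-4\partial_x^3+6w\partial_x+3w_x-3i\,\partial_x^{-1}w_y .
\]
A direct computation gives $[i\partial_y+\partial_x^2-w,B]=k$.

Let $\chi=\frac d{d\epsilon}\psi[w+\epsilon k,\theta]\big|_{\epsilon=0}$. Differentiating \eqref{volterra}, we see that $\chi\in C(\R;L^2)$ solves
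\[
i\chi_y+\chi_{xx}-w\chi=k\psi .
\]
Moreover, $\|\chi(y)\|_{L^2}\lesssim\|1_{(-\infty,y)}k\|\to0$ as $y\to-\infty$.

The function $B\psi-\psi[w,A\theta]$ solves the same equation. By Proposition \ref{dens} (d) and interpolation, $\Omega(y;w)\theta$ converges in every $H^m(\R)$ to $\theta$ as $y\to-\infty$, and to $S(w)\theta$ as $y\to+\infty$. The coefficients of $B-A$ belong to $H^\infty(\R^2)$, so they tend to zero uniformly in $x$ as $|y|\to\infty$. Thus $B\psi-\psi[w,A\theta]$ also tends to zero in $L^2_x$ as $y\to-\infty$. The homogeneous equation conserves the $L^2$ norm, and therefore
\begin{equation}\label{chi}
\chi+\psi[w,A\theta]=B\psi .
\end{equation}
Applying $U(-y)$ and letting $y\to+\infty$ gives \eqref{laxS}.

For \eqref{laxY} we may take $G=\langle\cdot,\theta\rangle\theta$, so that $[A,G]=\langle\cdot,\theta\rangle A\theta+\langle\cdot,A\theta\rangle\theta$. By \eqref{square}, polarization and \eqref{chi}, the left side of \eqref{laxY} equals $2\partial_x\big(2\operatorname{Re}\bar\psi B\psi\big)$.

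Put $\rho=|\psi|^2$ and $j=\operatorname{Im}\bar\psi\psi_x$. Equation \eqref{schr} gives
\begin{equation}\label{fluid}
\rho_y=-2j_x,\qquad j_y=\tfrac12\rho_{xxx}-2\partial_x|\psi_x|^2-w_x\rho .
\end{equation}
Hence
\[
2\operatorname{Re}\bar\psi B\psi=-4\rho_{xxx}+12\partial_x|\psi_x|^2+6(w\rho)_x=-\rho_{xxx}-6j_y+6w\rho_x .
\]
Since $v=2\rho_x$ and $\partial_x^{-1}v_y=-4j_x$, applying $2\partial_x$ gives \eqref{laxY}.
\end{proof}

For $G\in\fS$ we write $G_t=e^{tA}Ge^{-tA}$. By \eqref{intertwine}, this is a strongly continuous group of isometries of $\fS$ which commutes with translations.

\begin{proposition}[Dressing of solutions]\label{commute}
Let $z$ be a solution from Lemma \ref{smooth} (b), and let $G\in\fS^\infty$. Then $t\mapsto\Gamma_{G_t}(z(t))$ is a smooth solution.
\end{proposition}

\begin{proof}
Assume first that $G$ is as in Lemma \ref{lax}. Then so is $G_t$, and $\partial_tG_t=[A,G_t]$. Put
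\[
w(s,t)=\Gamma_{sG_t}(z(t)),\qquad v=\partial_sw=Y_{G_t}(w).
\]
The function $w$ is $C^1$ with values in $\cH$. By (E), it is continuous with values in $\cH^\infty$.

Fix $t$. By \eqref{square} and \eqref{fluid}, $\partial_x^{-1}v_y$ is a finite linear combination of terms $\partial_x\operatorname{Im}\bar\psi\psi_x$. Proposition \ref{dens} (d) shows that $v$ and $\partial_x^{-1}v_y$ are continuous in $s$ with values in $\cH^\infty$. Integrating from $s=0$, where $w=z(t)\in\cD$, we obtain $w(s,t)\in\cD$. We also see that $\cK(w)$ is $C^1$ in $s$ with values in $\cH$, and that
\[
\partial_s\cK(w)=Lv+6(wv)_x .
\]
On the other hand, the variational equation for the flow is
\[
\partial_sw_t=dY_{G_t}(w)w_t+Y_{[A,G_t]}(w).
\]
By \eqref{laxY}, the error $e=w_t-\cK(w)\in\cH$ solves the linear equation
\[
\partial_se=dY_{G_t}(w)e,\qquad e|_{s=0}=0 .
\]
So $e=0$, and $w(1,\cdot)$ is a smooth solution.

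Now let $G\in\fS^\infty$. The operators $1_{|p|\le m}G1_{|p|\le m}$ converge to $G$ in $\fS^\infty$. Each of them is the limit in $\fS^\infty$ of the partial sums of its eigenfunction expansion, whose eigenfunctions have Fourier support in $[-m,m]$. Thus $G$ is a limit in $\fS^\infty$ of operators $G^n$ of the kind just treated. By (E), $\Gamma_{G^n_t}(z(t))\to\Gamma_{G_t}(z(t))$ in $\cH^\infty$, locally uniformly in $t$. We pass to the limit in \eqref{duhamel}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{small}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\phi_0\in\cH$, and take $\cO$, $K$ and $G$ from Proposition \ref{reduce}. For $\phi\in\cO$, let $z_\phi$ be the solution from Lemma \ref{smooth} (b) with initial value $\Gamma_{G(\phi)}(\phi)\in P_K\cH$. Define
\begin{equation}\label{formula}
\Phi_t\phi=\Gamma_{-G(\phi)_t}\big(z_\phi(t)\big),\qquad t\in\R .
\end{equation}
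This is a continuous function of $t$ with values in $\cH$, and $\Phi_0\phi=\phi$.

The maps $\phi\mapsto G(\phi)_t$ and $\phi\mapsto z_\phi(t)$ are bounded and Lipschitz on $\cO$, uniformly for $|t|\le T$. Since $\Gamma$ is Lipschitz on bounded sets, \eqref{formula} satisfies the estimate in (c).

If $\phi\in\cO\cap\cH^\infty$, then $G(\phi)\in\fS^\infty$. By Proposition \ref{commute}, \eqref{formula} is a smooth solution, and it is the only one by Lemma \ref{smooth} (a). Since $\phi_0$ is arbitrary, this proves (a).

As $\cH^\infty$ is dense, the local definitions \eqref{formula} agree on overlaps. They give the unique continuous extension $\Phi$. The group law and the identity $\Phi_t\tau_a=\tau_a\Phi_t$ hold on $\cH^\infty$ by uniqueness, and on $\cH$ by continuity. This proves (b) and (c).

For (d), let $\tau_h$ denote translation by $h$ in $x$. For $|s|<1/2$, Plancherel's theorem gives
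\begin{equation}\label{besov}
\|f\|_{\dot H^{s,0}}^2=c_s\int_\R\|\tau_hf-f\|^2\,\frac{dh}{|h|^{2+2s}} .
\end{equation}
Let $u=\Phi\phi$ and $u_n=\Phi P_n\phi$. The $u_n$ are smooth solutions, and $u_n\to u$ in $C([-T,T];\cH)$. Apply (c) with $\phi_0=\phi$. For small $|h|$, large $n$ and $|t|\le T$ we get
\[
\|\tau_hu(t)-u(t)\|+\|\tau_hu_n(t)-u_n(t)\|\le C\|\tau_h\phi-\phi\| .
\]
By \eqref{besov} and dominated convergence, $u_n\to u$ in $C([-T,T];\dot H^{s,0})$. When $s=0$, this lets us pass to the limit in the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
For a solution $z$ from Lemma \ref{smooth} (b) and $\theta,\theta'\in H^\infty(\R)$, identity \eqref{laxS} shows that $\langle S(z(t))e^{tA}\theta,e^{tA}\theta'\rangle$ is constant in $t$. The union of the spaces $P_K\cH$ is dense, so by Theorem \ref{main}
\begin{equation}\label{conserve}
S(\Phi_t\phi)=e^{tA}S(\phi)e^{-tA}\qquad\text{for all }\phi\in\cH .
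\end{equation}

For small $\phi$, put
\[
\Psi(\phi)=\cT^{-1}\big(i\log S(\phi)\big),
\]
where the logarithm is given by its power series at $1$. Since $S(\phi)$ is unitary, $\Psi(\phi)\in\cH$. By Proposition \ref{scat}, $\Psi$ is real analytic, with $\Psi(0)=0$ and $d\Psi(0)=1$. Choose $\varepsilon$ so that $\|d\Psi-1\|\le1/3$ on the ball of radius $4\varepsilon$. Then $\Psi$ is an analytic diffeomorphism of this ball onto its image, and
\[
\tfrac23\|\phi\|\le\|\Psi(\phi)\|\le\tfrac43\|\phi\| .
\]
By \eqref{intertwine} and \eqref{conserve}, $\Psi(\Phi_t\phi)=W(t)\Psi(\phi)$ as long as $\Phi_t\phi$ stays in the ball. During that time $\|\Phi_t\phi\|\le2\|\phi\|$. If $\|\phi\|<\varepsilon$, a continuity argument extends both statements to all $t$.

It remains to prove scattering. Put $\Psi_t=W(-t)\Psi W(t)$. We claim that $\Psi_t(V)$ converges as $t\to\pm\infty$ for each $V$ with $\|V\|<4\varepsilon$. The maps $\Psi_t$ are uniformly Lipschitz, so we may assume $\widehat V\in C_c^\infty(\{\xi\ne0\})$. Let $h=W(t)V$. It suffices to show that $e^{-tA}S(h)e^{tA}-1$ converges in $\fS_2$.

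The Hessian of $\omega$ has determinant $36$. Stationary phase, together with integration by parts in $\eta$ for $|y|\gg|t|$, gives
\[
|h(x,y)|\le C_V|t|^{-1}\langle y/t\rangle^{-2},\qquad |t|\ge1 .
\]
Given $\delta>0$, we can therefore split $\R$ into consecutive intervals $I_1,\dots,I_n$, independent of $t$, such that
\[
\nu_h(|t|I_j)\le\delta,\qquad \nu_h(\R)\le C_V .
\]
Put $h_j=1_{|t|I_j}h$. By \eqref{volterra},
\[
\|S(h_j)-1+i\cT h_j\|_2\lesssim\nu_h(|t|I_j)\|h_j\| .
\]
The same bound holds with $e^{-i\cT h_j}$ in place of $S(h_j)$, because $\|\cT h_j\|_{\op}\le\nu_h(|t|I_j)$. All these factors are unitary, so \eqref{product} gives
\begin{equation}\label{riemann}
\big\|S(h)-e^{-i\cT h_n}\cdots e^{-i\cT h_1}\big\|_2\lesssim\sum_j\nu_h(|t|I_j)\|h_j\|\le(C_V\delta)^{1/2}\|V\| .
\end{equation}

By \eqref{intertwine},
\[
e^{-tA}(\cT h_j)e^{tA}=\cT\big(W(-t)1_{|t|I_j}W(t)V\big).
\]
For fixed $\xi$, the operator $W(-t)1_{|t|I_j}W(t)$ is the spectral projection of $y/|t|\mp6\eta/\xi$ onto $I_j$, where $\pm$ is the sign of $t$. It converges strongly to the multiplier $1_{I_j}(\mp6\eta/\xi)$ as $t\to\pm\infty$. Hence the finite product in \eqref{riemann}, conjugated by $e^{-tA}$, converges in $1+\fS_2$. Since $\delta$ is arbitrary, the claim follows.

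Denote the limits by $\Psi_\pm$. Each map $\Psi_\pm-1$ vanishes at $0$ and has Lipschitz constant at most $1/3$. For $\|\phi\|<\varepsilon$, the contraction principle gives $\phi_\pm$ with $\|\phi_\pm\|\le2\varepsilon$ and $\Psi_\pm(\phi_\pm)=\Psi(\phi)$. We also have $\Psi_t(W(-t)\Phi_t\phi)=\Psi(\phi)$. Therefore
\[
\tfrac23\|W(-t)\Phi_t\phi-\phi_\pm\|\le\|\Psi_\pm(\phi_\pm)-\Psi_t(\phi_\pm)\|\to0\qquad(t\to\pm\infty).\qedhere
\]
\end{proof}

\end{document}
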